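# Archimedean Ichino–Ikeda periods and arithmetic models of Harish-Chandra modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the arithmetic nature of the archimedean Ichino–Ikeda integrals for all orthogonal, unitary and general linear pairs, in every signature, for all tempered representations and all $K$-finite vectors. In each tempered family the integral is a ratio of Gamma factors, read off from the $L$-parameter, times a rational function. This function is integral at every prime beyond a bound that is linear in the weights. For cohomological representations the period is an explicit power of $\pi$ times a Galois-equivariant number, and it is integral at those primes on the lattices generated by minimal $K$-types.

## Introduction

### 0.1. Arithmetic background

Harris [Ha] put rational structures on Harish-Chandra modules in order to read special value formulas as relations between periods. Hayashi and Januszewski [HJ] constructed projective models over rings such as $\mathbf Z[1/2]$, which allow periods to be normalized up to units.

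To use such a normalization, one must know the values taken on the model by the archimedean factor of the formula. In the formula of Ichino–Ikeda [II] and its unitary version [NH], this factor is

$$\alpha_X(v,v^\vee)=\int_H\langle hv,v^\vee\rangle\,dh\qquad(v\in X,\ v^\vee\in X^\vee).$$

Here $X$ is a tempered Harish-Chandra module of $G=G_V\times G_W$, and $H$ is the diagonal copy of $G_W$. The construction of the models says nothing about this integral. We identify its transcendental part and bound the primes in its denominator.

### 0.2. Archimedean periods

For compact groups the question reduces to Schur orthogonality; see [GS] for applications. In the noncompact case, rationality was made a hypothesis in the work of Grobner–Harris–Lin [GHL] on Deligne's conjecture. The closest result to ours is due to Januszewski [Ja]. He evaluates the integral on minimal $K$-types for the pairs of discrete series of $\mathrm U(n-1,1)\times\mathrm U(n-2,1)$ that occur in [GHL].

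For general linear groups one can use Rankin–Selberg integrals. See [Jq] for polynomiality, [IM] for minimal $K$-types, [HMN] for integrality at complex places, and [BLYZ] for spherical vectors. Non-archimedean periods in families are studied in [CF].

### 0.3. Translation to spherical representations

We test a representation against a polynomial $f$ on $K$ and an element of $U(\mathfrak g)$. After averaging, $f$ extends to $H\backslash G$. On a central extension it becomes a polynomial in vectors of minuscule representations.

Tensoring with one of these representations removes one factor of $f$. A minuscule weight can move a discrete series to a wall, but never across it. On the wall the representation is a summand of an induced one, so it deforms in a larger tempered family, and we can continue. When $f$ has become constant, only spherical principal series contribute. There we compute the integral.

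Translation functors have been applied to branching multiplicities by Kobayashi–Speh [KS]. The doubling argument in our spherical computation goes back to Murase–Sugano [MS].

### 0.4. Results and organization of this paper

Let $(G_V,G_W)$ be one of the pairs

$$(\mathrm{SO}(p+1,q),\mathrm{SO}(p,q)),\quad(\mathrm{SO}_{n+1}(\mathbf C),\mathrm{SO}_n(\mathbf C)),\quad(\mathrm U(p+1,q),\mathrm U(p,q)),$$
$$(\mathrm{GL}_{n+1}(\mathbf R),\mathrm{GL}_n(\mathbf R)),\quad(\mathrm{GL}_{n+1}(\mathbf C),\mathrm{GL}_n(\mathbf C)),$$

with its standard $\mathbf Q$-structure and maximal compact subgroup. The measure $dh$ comes from a rational top form. Put $\delta(G)=\operatorname{rk}G-\operatorname{rk}K$, and likewise for other groups.

If an archimedean $L$-factor is $L(z,\psi)=\prod\Gamma_{\mathbf R}(z+a_j)$, put $\gamma(z,\psi)=\prod\Gamma(\frac{z+a_j}2)$. Let $r$ be the tensor product representation of ${}^LG$ in the Ichino–Ikeda formula. For an $L$-parameter $\phi$ set

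$$\Omega(\phi)=\pi^{(\dim H+\delta(G_V)-\delta(H))/2}\;\frac{\gamma(\frac12,r\circ\phi)}{\gamma(1,\operatorname{Ad}\circ\phi)}.$$

A *test pair of degree $\le B$* is a pair $(f,u)$ of the following kind. The function $f$ is a monomial of degree $\le B$ in the real matrix entries of $K$. The element $u$ is a product of at most $B$ members of a fixed rational basis of $\mathfrak g$. For tempered $\phi$, let $X_\phi$ be the direct sum of the $L$-packet, and put

$$J_\phi(f,u)=\int_H\operatorname{tr}\big(X_\phi(h)X_\phi(f)X_\phi(u)\big)\,dh.$$

**Theorem A** (Theorem 3.3.1). *There is an integer $c$, depending only on the groups and the choices above, with the following property. Let $\phi$ be a tempered parameter of a Levi subgroup $L$, with real infinitesimal character of length $\le B$. Let $\phi_s$, $s\in i\mathfrak a_L^*$, be its unramified twists. Put $R=\mathbf Z[i,1/(cB)!]$. For every test pair of degree $\le B$,*

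$$J_{\phi_s}(f,u)=\Omega(\phi_s)\,\frac{P(s)}{Q(s)}.$$

*Here $P\in R[s]$, and $Q$ is a product of forms $\langle\theta,s\rangle+k/2$, with $\theta$ a weight of $r\oplus\operatorname{Ad}$, $k\in\mathbf Z$ and $|k|\le cB$. Moreover $J_\phi(f,u)\in\Omega(\phi)R$.*

Every tempered parameter of $G$ is of the form $\phi_s$. For individual modules we obtain the following.

**Theorem B** (Theorems 4.1.1 and 4.2.1, Lemma 1.3.3). *Let $X$ be an irreducible tempered module with parameter $\phi$ and real infinitesimal character of length $\le B$.*

1. *On any model of $X$ over a field $k\subset\mathbf C$, the form $\alpha_X/\Omega(\phi)$ takes values in $k$.*
2. *Let $\tau$ be a $K$-type of multiplicity one with weights of length $\le B$. Take dual $R$-forms of $\tau$ and $\tau^\vee$. Then $\alpha_X/\Omega(\phi)$ takes values in $R$ on the vectors obtained from them by elements of $U(\mathfrak g_R)$ of order $\le B$.*
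3. *If $X$ has the infinitesimal character of an algebraic representation, one may replace $\Omega(\phi)$ in (1) and (2) by $\pi^{e(H)}$, where*
$$e(H)=\tfrac12(\dim H+\operatorname{rk}H)-\delta(H).$$

Part (2) applies to the lowest step of the filtration on the tempered models of [HJ, §5.1]. This is the lattice that computes their relative Lie algebra cohomology [HJ, §5.4].

A bound of linear size is necessary. For $\mathrm{SO}(3)\times\mathrm{SO}(2)$, testing a distinguished $X$ against the character of $X^\vee$ gives $\operatorname{vol}(H)/\dim X$. We make no claim at the primes $\le cB$, nor about nonvanishing modulo a prime. Our rational structures are those of [HJ]. Harris' de Rham structures differ from them by CM periods, as discussed in [Ja].

Section 1 sets up tempered families. Section 2 treats spherical representations. Section 3 proves Theorem A, and Section 4 applies it to models. The appendix bounds the denominators of an averaging operator.

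## Notation and Convention

**Groups.** Let $E$ be one of the following algebras with involution:

- $\mathbf R$ or $\mathbf C$ with the trivial involution (the *orthogonal cases*);
- $\mathbf C$ with conjugation;
- $\mathbf R^2$ or $\mathbf C^2$ with the swap.

A *standard space* is $U=E^m$ with a form $\sum\pm x_j\bar y_j$. Its special orthogonal or unitary group is $G_U$. When $G_U$ is complex or general linear, the signs do not affect its isomorphism class, and we take them to alternate. The subgroup $K_U$ preserves the standard Euclidean norm. Rational structures come from replacing $\mathbf R,\mathbf C$ by $\mathbf Q,\mathbf Q(i)$. All these groups split over $\mathbf Q(i)$. Dimension and rank are the absolute ones of the $\mathbf Q$-group.

We write $V=W\oplus Ee$ with $\dim W=n$, and $K=K_V\times K_W$, $K_H=K\cap H$.

**Representations.** For a module $X$ we write $X(g)$ and $X(u)$ for the operators on its smooth globalization. We put $X(f)=\int_Kf(k)X(k)\,dk$, using the probability measure. Induction is normalized. We set
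$$\Gamma_2(x)=\Gamma(\tfrac x2)\Gamma(\tfrac{x+1}2)=2^{1-x}\sqrt\pi\,\Gamma(x).$$

**Rings.** Throughout, $B$ is a positive integer, $N=cB$ and $R=\mathbf Z[i,1/N!]$. The constant $c$ is enlarged finitely many times, independently of $B$. In particular, any fixed finite set of objects over $\mathbf Q(i)$ is defined over $R$.

## 1. Tempered families

### 1.1. A central extension

Call an irreducible algebraic representation *minuscule* if its weights form a single Weyl orbit. Its weights $\mu$ then have multiplicity one and satisfy $|\langle\mu,\beta^\vee\rangle|\le1$ for all roots $\beta$.

In the orthogonal cases put
$$\tilde G=(\mathrm{GSpin}(V)\times\mathrm{GSpin}(W))/E^\times.$$
This group contains $H=\mathrm{GSpin}(W)/E^\times$ and surjects onto $G$ with kernel $E^\times$. Let $\tilde K$ be the maximal compact subgroup of the preimage of $K$. It surjects onto $K$.

The dual group of $\tilde G$ consists of the pairs in $\mathrm{GSp}\times\mathrm{GSO}$ with mutually inverse similitudes, taken twice if $E=\mathbf C$. Hence $r$ and the adjoint representation of ${}^LG$ extend to ${}^L\tilde G$. We define $\Omega$ for $\tilde G$ by these extensions and the same power of $\pi$. In the remaining cases put $\tilde G=G$.

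**Lemma 1.1.1.** *There are finitely many minuscule subrepresentations $F\subset\mathcal O(H\backslash\tilde G)$, defined over $\mathbf Q(i)$, such that the matrix entries of $(g_1,g_2)\mapsto g_2^{-1}g_1\in G_V$ are polynomials of degree $\le2$ in their elements.*

*Proof.* Outside the orthogonal cases, the entries themselves span a sum of minuscule representations.

In the orthogonal cases $H\backslash\tilde G=\mathrm{GSpin}(V)$. Take the entries of $g$ and $g^{-1}$ in the full spin module $S$, and their complex conjugates. The restriction of $S$ to $\mathrm{GSpin}(W)$ is a sum of spin or half-spin modules. So these entries span a sum of minuscule representations. Finally, the vector representation embeds in $\operatorname{End}S$. ∎

We fix bases of these $F$ over $\mathbf Q(i)$ and call their members *basic functions*.

### 1.2. Parameters

The rest of this section applies to both $G$ and $\tilde G$. Let $T$ be the abstract Cartan subgroup. Up to conjugacy, an $L$-parameter is a pair $\phi=(\lambda,y)$. Here $\lambda\in\mathfrak t^*$, and $y$ is an element of the non-identity component of the $L$-group that normalizes the dual torus and satisfies $y^2=\exp(2\pi i\lambda)$. The homomorphism is
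$$\phi(z)=z^\lambda\bar z^{y\lambda},\qquad\phi(j)=\exp(-\pi i\lambda)\,y$$
(see [ABV, Ch. 5]). The infinitesimal character is $\lambda$. If $\phi$ is bounded and $\lambda$ is real, then $y\lambda=-\lambda$ and $\lambda\in\frac12X^*(T)$. For $\mu\in X^*(T)$ put
$$\phi+\mu=(\lambda+\mu,y).$$

**Definition 1.2.1.** A *family* $(L,\phi)$ consists of a standard Levi subgroup $L$ and a parameter $\phi$ of $L$ with $\lambda\in\frac12X^*(T)$, such that $\phi_s=|\cdot|^s\phi$ is bounded for some real $s=s_\phi\in\mathfrak a_L^*$. The family is *discrete* if $\phi$ is a discrete parameter of $L$.

Let $X^L_\phi$ be the direct sum of the $L$-packet of $L$, or zero if $\phi$ is not relevant. Put
$$X_{\phi,s}=\operatorname{Ind}(X^L_\phi\otimes e^s).$$
We realize these modules in the compact picture, on a space independent of $s$. The Lie algebra then acts by operators that are affine in $s$.

We use two standard properties of the Langlands classification.

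**(L1)** If $\phi$ is relevant, it is conjugate to a discrete parameter $\phi'$ of a standard Levi subgroup $L'\subset L$, and $X_\phi^L=\operatorname{Ind}_{L'}^LX^{L'}_{\phi'}$ ([La], [KZ]).

**(L2)** If $\phi$ is discrete, then $\lambda$ is regular and integral for $L$. If $\lambda+\mu$ lies in the closed Weyl chamber of $L$ containing $\lambda$, the translation functor from $\lambda$ to $\lambda+\mu$ takes $X^L_\phi$ to $X^L_{\phi+\mu}$ ([ABV, Chs. 8 and 16]; compare [KZ] and [Sh, §4.3]).

**Lemma 1.2.2.** *Let $(L,\phi)$ be a discrete family and $F$ a minuscule representation. Then $(L,\phi+\mu)$ is a family for each weight $\mu$ of $F$. For $s$ outside finitely many hyperplanes:*

1. *$\lambda+s$ is regular, and the elements $\lambda+s+\mu$ are pairwise non-conjugate;*
2. *the component of $X_{\phi,s}\otimes F$ at $\lambda+s+\mu$ has the same composition factors as $X_{\phi+\mu,s}$.*

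*Proof.* The fixed space of $y$ is $\mathfrak a_L^*$. So $\phi+\mu$ becomes bounded at $s_\phi-\frac12(\mu+y\mu)$.

For a root $\beta$ of $L$ we have $|\langle\lambda,\beta^\vee\rangle|\ge1\ge|\langle\mu,\beta^\vee\rangle|$. Hence every $\lambda+\mu$ lies in the closed chamber of $\lambda$. The other coroots are nonzero on $\mathfrak a_L^*$, which gives regularity.

Suppose $w(\lambda+s+\mu)=\lambda+s+\mu'$ for all $s$. Then $w$ fixes $\mathfrak a_L^*$, so it lies in the Weyl group of $L$. Since $\lambda+\mu$ and $\lambda+\mu'$ lie in one closed chamber, $\mu=\mu'$.

Finally, $X_{\phi,s}\otimes F$ has the composition factors of $\operatorname{Ind}(X^L_\phi\otimes F|_L\otimes e^s)$. Now apply (L2). ∎

### 1.3. Gamma factors

An *admissible form* on $\mathfrak a_L^*$ is a nonzero function $\langle\theta,s\rangle+k/2$, where $\theta$ is a weight of $r\oplus\operatorname{Ad}$, $k\in\mathbf Z$ and $|k|\le N$. Let $R[s]$ be the $R$-algebra of functions on $\mathfrak a_L^*$ generated by the cocharacters of $T$. Let $A(L)$ be its localization at all admissible forms.

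**Lemma 1.3.1.** *Let $L'\subset L$. If an element of $A(L')$ is regular at a point of $\mathfrak a_L^*$, its restriction to $\mathfrak a_L^*$ lies in $A(L)$. The same holds for restriction from a family of $\tilde G$ to one of $G$. If the element is regular at $0$, its value there lies in $R$.*

*Proof.* Write the element as $P/\prod l_j$. A form $l_j$ that vanishes at the given point divides $P$ over $\mathbf Q(i)$. One of its linear coefficients is a nonzero integer from a fixed finite list, hence a unit. So the quotient lies in $R[s]$. After these cancellations, every remaining form restricts to an admissible form. ∎

**Lemma 1.3.2.** *In Lemma 1.2.2, assume that $F$ is one of the fixed representations and that $|\lambda|=O(B)$. Then $\Omega((\phi+\mu)_s)/\Omega(\phi_s)$ is a unit of $A(L)$.*

*Proof.* Decompose $r$ and $\operatorname{Ad}$ according to the $y$-orbits of weights $\theta$. An orbit of size two contributes factors
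$$\Gamma_2\big(z+\langle\theta,s\rangle+\max(\langle\theta,\lambda\rangle,\langle y\theta,\lambda\rangle)\big).$$
A fixed weight contributes factors
$$\Gamma\big(\tfrac12(z+\langle\theta,\lambda+s\rangle+\epsilon)\big),$$
where $\epsilon\in\{0,1\}$ and $(-1)^\epsilon$ is an eigenvalue of $\phi(j)$.

Passing to $\phi+\mu$ multiplies this eigenvalue by $(-1)^{\langle\theta,\mu\rangle}$. In both cases the argument therefore changes by a bounded integer. Arguments independent of $s$ are positive, because both parameters have a bounded twist. The functional equation of $\Gamma$ gives the claim. ∎

**Lemma 1.3.3.** *Let $\phi$ be a tempered parameter of $G$ with the infinitesimal character of an algebraic representation, of length $\le B$. Then $\Omega(\phi)/\pi^{e(H)}$ is a unit of $\mathbf Z[1/N!]$.*

*Proof.* We have $y\lambda=-\lambda$. The weights of $r$ take values in $\frac12+\mathbf Z$ on $\lambda$, and the coroots take nonzero integer values. So $y$ fixes none of them. Each orbit contributes $\Gamma_2$ of a positive integer, which is $\sqrt\pi$ times a unit.

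In each of the five cases, $\dim r=2(\dim H+\operatorname{rk}H)$ and $G$ has $\dim H$ positive roots. The Cartan subgroup attached to $\phi$ has no real roots, so it is fundamental. Thus the zero weight space of $\operatorname{Ad}$ contributes $\pi^{\delta(G)/2}$. Adding the exponents gives $e(H)$. ∎

### 1.4. Convergence

Let $\Xi$ be Harish-Chandra's function. On $G_W$ we have $\Xi_{G_V}\ll\Xi_{G_W}\|\cdot\|^{-\epsilon}$ for some $\epsilon>0$, by comparing the half sums of positive roots. Hence
$$\int_H\Xi(h)\|h\|^\epsilon\,dh<\infty$$
for small $\epsilon>0$.

Let $m_s$ be a matrix coefficient of $X_{\phi,s}$ between fixed $K$-finite vectors. Its expression as an integral over $K$ gives
$$|m_s(g)|\le C\,\Xi(g)\,\|g\|^{C|\operatorname{Re}s-s_\phi|}.\tag{1.4.1}$$
So $\int_Hm_s$ is holomorphic for $\operatorname{Re}s$ near $s_\phi$. On this tube we put
$$J_{\phi,s}(f,u)=\int_H\operatorname{tr}\big(X_{\phi,s}(h)X_{\phi,s}(f)X_{\phi,s}(u)\big)\,dh.$$
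The function $\Omega(\phi_s)$ is holomorphic and nonzero there.

**Lemma 1.4.1.** *Let $(L,\phi)$ and $(L,\phi')$ be families. Suppose a function $m_s(h)$ on $H$ is a $\mathbf C[s]$-linear combination of matrix coefficients of $X_{\phi,s}$, and also of $X_{\phi',s}$. Then $\int_Hm_s$ is holomorphic on a convex tube containing $s_\phi$ and $s_{\phi'}$.*

*Proof.* For fixed $h$ the function is entire, with polynomial growth in vertical strips. For $\operatorname{Re}s$ near either point, (1.4.1) bounds it by $C(1+|s|)^C\,\Xi(h)\|h\|^\epsilon$. The three lines theorem, applied with a Gaussian factor, gives the bound $O(\Xi(h)\|h\|^\epsilon)$ locally uniformly on the convex hull. ∎

## 2. Spherical representations

### 2.1. The integral of a spherical function

**Proposition 2.1.1.** *There is $c_0\in\mathbf Q^\times$ such that $J_\phi(1,1)=c_0\,\Omega(\phi)$ for the parameter $\phi$ of every tempered spherical principal series of $G$.*

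We first recall the Berezin transform. Let $U$ be a standard space of dimension $m$. Put $\varrho_m=\frac{m-2}2$ in the orthogonal cases and $\varrho_m=\frac{m-1}2$ otherwise. Set
$$\eta(g)=\det{}_{\mathbf R}\Big(\frac{1+g^*g}2\Big)^{1/2}\qquad(g\in G_U).$$
Define sets $\Sigma_j$ by the following table.

| | $\mathrm{SO}(p,q)$ | $\mathrm{SO}(\mathbf C)$ | $\mathrm U(p,q)$ | $\mathrm{GL}(\mathbf R)$ | $\mathrm{GL}(\mathbf C)$ |
|---|---|---|---|---|---|
| $j$ odd | $\{\frac12\}$ | $\{\frac12,1\}$ | $\{1\}$ | $\{\frac12\}$ | $\{\frac12,1\}$ |
| $j$ even | $\emptyset$ | $\emptyset$ | $\{\frac12\}$ | $\{\frac12\}$ | $\{\frac12,1\}$ |

Let $Y$ be a tempered spherical principal series of $G_U$, with spherical function $\varphi_Y$. Let $\gamma(z,Y)$ be attached to its standard $L$-factor over $E$. For a general linear group this factor is $L(z,Y)L(z,Y^\vee)$. For $\operatorname{Re}t>\varrho_m$,

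$$b_U(t,Y):=\int_{G_U}\eta(g)^{-t}\varphi_Y(g)\,dg=C_U\,\frac{\gamma(t-\varrho_m,Y)}{\prod_{j=2}^{m+1}\prod_{x\in\Sigma_j}\Gamma_2(t-\varrho_j+x)},\tag{2.1.1}$$

with $C_U$ independent of $t$ and $Y$ ([Ne], [Zh]). The denominator is determined by continuation to $\varphi_Y=1$, where the integral is Selberg's. For complex orthogonal groups this corrects a misprint in the preprint version of [Ne].

Write $a\sim b$ if $a/b$ is a nonzero rational constant. Fibering into spheres gives
$$\operatorname{vol}K_U\sim\pi^{(\dim K_U+\operatorname{rk}K_U)/2}.$$
Now let $t\to\infty$ in (2.1.1). The numerator and denominator contain equally many factors $\Gamma(\frac{t+a}2)$, so their ratio is asymptotic to a power of $t/2$. The integral is asymptotic to $\operatorname{vol}(K_U)\int_{\mathfrak p_U}e^{-t\operatorname{tr}(x^2)/4}dx$. Therefore
$$C_U^2\sim\pi^{\dim G_U+\operatorname{rk}K_U}.\tag{2.1.2}$$

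*Proof of Proposition 2.1.1.* Denote the integral by $\Phi_{V,W}$. We use induction on $n$.

Suppose $V$ is definite or $H$ is trivial. Then $\Phi_{V,W}=\operatorname{vol}H$. The function $\Omega$ is constant, and Lemma 1.3.3 for the trivial representation gives the claim.

Otherwise write $W=W'\oplus Ee'$, where $e'$ is a basis vector whose sign is opposite to that of $e$. Take the last basis vector if the signs alternate. Put $H'=G_{W'}$. The stabilizer $P\subset G_V$ of the isotropic line $E(e+e')$ has Levi factor $E^\times\times H'$. By Witt's theorem, $H'\backslash H$ is open in $P\backslash G_V$, with complement of measure zero.

Write the representation as $Y\boxtimes Y'$ with
$$Y=\operatorname{Ind}_P(|\cdot|_E^z\otimes Y'').$$
For general linear groups this is achieved after twisting $Y$ and $Y'$ by opposite powers of $|\det|$, which changes neither side. Let $v',v''$ be the spherical vectors of $Y',Y''$, and put $t=\varrho_{n+1}+z$. The spherical vector of $Y$ is
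$$\xi_z(n_0amk)=|a|_E^t\,Y''(m)v'',$$
where $n_0$ lies in the unipotent radical of $P$, $a\in E^\times$, $m\in H'$ and $k\in K_V$.

*Step 1.* For $h=n_0amk\in H$ and $h'\in H'$ we claim that
$$\eta(h'h)=|a|_E^{-1}\,\eta(h'm).\tag{2.1.3}$$
Consider the real linear map
$$W\to V\oplus W',\qquad x=x'+\zeta e'\mapsto\big(h^{-1}(x'+\zeta(e+e')),\ h'x'\big).$$
We compute its volume distortion, relative to the case $h=h'=1$, in two ways.

Since $h$ fixes $e$, the squared norm of the image is $|h^{-1}x|^2+|h'x|^2$. So the distortion is $\eta(h'h)$.

On the other hand, $k$ is an isometry and may be dropped. The map then scales the line $E(e+e')$ by $a^{-1}$. Modulo that line it is $x'\mapsto(m^{-1}x',h'x')$. This proves (2.1.3).

It follows that
$$\int_{H'}\eta(h'h)^{-t}\,Y''(h')^{-1}v''\,dh'=b_{W'}(t,Y'')\,\xi_z(h).\tag{2.1.4}$$

*Step 2.* Compute the invariant pairing on $Y$ over $H'\backslash H$. If $\alpha'$ is the period form of the pair $(W,W')$, we get
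$$\Phi_{V,W}=\kappa\iint_{(H'\backslash H)^2}\alpha'\big(h_1v'\otimes\xi_z(h_1),\ h_2v'^\vee\otimes\xi^\vee_{-z}(h_2)\big)\,dh_1\,dh_2,$$
where $\kappa^{-1}\sim\operatorname{vol}\big(K_V/(K_V\cap P)\big)$.

Insert (2.1.4) in each variable and use the $H'$-invariance of $\alpha'$. The integrals over $H'$ and $H'\backslash H$ combine to $\int_H\eta(h)^{-t}hv'\,dh=b_W(t,Y')v'$. Thus
$$\Phi_{V,W}=\kappa\,M(z)M(-z)\,\Phi_{W,W'},\qquad M(z)=\frac{b_W(\varrho_{n+1}+z,Y')}{b_{W'}(\varrho_{n+1}+z,Y'')}.$$

The vector-valued integrals here are understood weakly. All scalar integrands are products of spherical functions and powers of positive functions. They are dominated by the integrands for $z=0$ with $\Xi$ in place of each spherical function. In that positive case the same computation is finite, so all interchanges are justified.

*Step 3.* By (2.1.1),
$$M(z)=\frac{C_W}{C_{W'}}\,\frac{\gamma(\frac12+z,Y')}{\gamma(1+z,Y'')\prod_{x\in\Sigma_{n+1}}\Gamma_2(x+z)}.$$
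Let $\Lambda$ be the ratio of Gamma factors in $\Omega$. The parameter of $Y$ is that of $Y''$ plus $|\cdot|^z\oplus|\cdot|^{-z}$. Decomposing $r$ and $\operatorname{Ad}$ accordingly gives
$$\frac{\Lambda_{V,W}}{\Lambda_{W,W'}}=\pi^{-\delta(E^\times)/2}\prod_\pm\frac{\gamma(\frac12\pm z,Y')}{\gamma(1\pm z,Y'')\prod_{x\in\Sigma_{n+1}}\Gamma(x\pm z)}.$$
The product over $\Sigma_{n+1}$ is the symmetric square or Asai factor of $|\cdot|^{\pm z}$.

Put $d=\dim H-\dim H'$ and $l=|\Sigma_{n+1}|=\operatorname{rk}H-\operatorname{rk}H'$. We have
$$\Gamma_2(x+z)\Gamma_2(x-z)\sim\pi\,\Gamma(x+z)\Gamma(x-z).$$
By (2.1.2) and the volume formula,
$$(C_W/C_{W'})^2\sim\pi^{d+l-\delta(H)+\delta(H')},\qquad\kappa^{-1}\sim\pi^{(d-\delta(G_V)+\delta(H')+\delta(E^\times))/2}.$$
Altogether,
$$\frac{\Phi_{V,W}}{\Lambda_{V,W}}\sim\pi^{(d+\delta(G_V)-2\delta(H)+\delta(H'))/2}\;\frac{\Phi_{W,W'}}{\Lambda_{W,W'}}.$$
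This exponent is the difference of the exponents in the definitions of $\Omega$ for the two pairs. ∎

### 2.2. Derivatives of a spherical function

**Lemma 2.2.1.** *The restriction map $\mathbf C[\mathfrak p]^K\to\mathbf C[\mathfrak p\cap\mathfrak h^\perp]^{K_H}$ is surjective.*

*Proof.* Identify $\mathfrak p\cap\mathfrak h^\perp$ with $\mathfrak p_V$. After complexification its elements are matrices
$$x=\begin{pmatrix}x'&b\\b'&d\end{pmatrix},\qquad x'\in\mathfrak p_W.$$
The group $K_H$ acts by conjugation. In the order of §0.4, the five cases are:

- $\mathrm S(\mathrm O_p\times\mathrm O_q)$ on odd skew matrices;
- $\mathrm{SO}_n$ on skew matrices;
- $\mathrm{GL}_p\times\mathrm{GL}_q$ on odd matrices;
- $\mathrm O_n$ on symmetric matrices;
- $\mathrm{GL}_n$ on all matrices.

Here "odd" refers to the grading by the signs of the basis vectors.

First drop the determinant condition in the first two cases. By the first fundamental theorem of invariant theory, the invariants are generated by $\operatorname{tr}x'^j$, $b'x'^jb$ and $d$. The identity
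$$\frac{\det(1-tx)}{\det(1-tx')}=1-td-\sum_{j\ge0}t^{j+2}\,b'x'^jb$$
shows that these are polynomials in the coefficients of the characteristic polynomials of $x$ and $x'$.

It remains to treat, in the first two cases, a polynomial $p$ that transforms by the determinant. Let $\mathrm{Pf}$ be the Pfaffian of whichever of $x,x'$ has even size. It is irreducible or zero. In the graded case it is the determinant of the off-diagonal block if that block is square, and zero otherwise.

A generic $x$ with $\mathrm{Pf}=0$ kills a non-isotropic vector of $W$, which can be taken homogeneous in the graded case. The reflection in this vector fixes $x$, so $p(x)=0$. Hence $p$ is $\mathrm{Pf}$ times an invariant of the larger group. Since $\mathrm{Pf}$ is the restriction of a $K$-invariant, we are done. ∎

**Proposition 2.2.2.** *Let $\phi_\nu$ be the parameter of the spherical principal series of $G$ or $\tilde G$ with imaginary parameter $\nu$. If $u$ is an element of the enveloping algebra over $R$ of order $O(B)$, then $J_{\phi_\nu}(1,u)\in\Omega(\phi_\nu)\,R[\nu]$.*

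*Proof.* Consider $G$ first. With $v_0,v_0^\vee$ the spherical vectors, we have
$$J(1,u)=\int_H\langle uhv_0,v_0^\vee\rangle\,dh.$$
This vanishes on $\mathfrak kU(\mathfrak g)+U(\mathfrak g)\mathfrak h$ and is invariant under $\operatorname{Ad}K_H$. By Lemma A.1 we may assume that $u$ is $K_H$-invariant.

By Lemma 2.2.1 there are rational elements $z_1,\dots,z_m\in U(\mathfrak g)^K$ whose symbols $\bar z_j$ generate the $K_H$-invariants of $S=\operatorname{Sym}(\mathfrak g/(\mathfrak h+\mathfrak k))$. By generic freeness [HR, Lemma 8.1], the quotient $S_R/R[\bar z_1,\dots,\bar z_m]$ is torsion-free once $c$ is large. So the symbol of $u$ is a polynomial in the $\bar z_j$ with coefficients in $R$.

By induction on the order, $u$ may therefore be replaced by a polynomial in the $z_j$ over $R$. Each $z_j$ acts on $v_0^\vee$ by a fixed polynomial in $\nu$. Now apply Proposition 2.1.1.

For $\tilde G$, the Lie algebra is the sum of $\mathfrak g$ and a central part, which acts by linear functions of $\nu$. A twist by a power of the absolute value of the similitude ratio makes the representation factor through $G$. This twist is trivial on $H$ and does not change $\Omega$. ∎

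## 3. Translation of periods

In this section $\mathfrak g$ is the Lie algebra of $\tilde G$ over $\mathbf Q(i)$. We write $U=U(\mathfrak g)$ and $Z$ for its center.

### 3.1. Compression to a primary component

Let $F$ be minuscule. Put
$$\mathcal S=\mathbf Q(i)[\mathfrak t^*]\Big[\prod_\beta(\beta^\vee)^{-1}\Big],\qquad\mathcal A=(U\otimes_Z\mathcal S)\otimes\operatorname{End}F.$$
Let $\Delta:U\to\mathcal A$ be the diagonal map. If $X$ has regular infinitesimal character $\lambda$, the fiber $\mathcal A_\lambda$ acts on $X\otimes F$.

**Lemma 3.1.1.** *There are idempotents $p_\mu\in\mathcal A$, indexed by the weights of $F$, that commute with $\Delta(U)$ and sum to $1$. They have the following properties.*

1. *If the $\lambda+\mu$ are pairwise non-conjugate, $p_\mu$ projects $X\otimes F$ onto its component at $\lambda+\mu$.*
2. *$p_\mu\mathcal Ap_\mu=\mathcal S\,\Delta(U)\,p_\mu$.*

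*Proof.* We use three classical facts; see [Jt] and [Jo].

- $U$ is free over $Z$, and its isotypic components for the adjoint action have finite rank.
- The annihilator of a Verma module $M(\lambda)$ is generated by its intersection with $Z$.
- Every ad-finite linear endomorphism of a Verma module comes from $U$.

By the second fact, $\mathcal A_\lambda$ acts faithfully on $M(\lambda)\otimes F$. This module has a flag with quotients $M(\lambda+\mu)$. Hence
$$\prod_\mu\big(\Delta z-z(\lambda+\mu)\big)=0\qquad(z\in Z).$$
Lagrange interpolation now defines $p_\mu$, satisfying (1), away from the affine subspaces
$$\{\lambda:w(\lambda+\mu')=\lambda+\mu''\},\qquad\mu'\ne\mu''.$$

Such a subspace has codimension one only if $w$ is a reflection $s_\beta$. Then $\mu''-\mu'$ is a multiple of $\beta$. The two weights have equal length, so $\mu''=s_\beta\mu'$, and the subspace is $\beta^\vee=0$. Since $\mathcal A$ is free over the normal ring $\mathcal S$, the $p_\mu$ extend to elements of $\mathcal A$.

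The isotypic components of $p_\mu\mathcal Ap_\mu$ are finitely generated over $\mathcal S$. So (2) may be checked on fibers. The summand $p_\mu(M(\lambda)\otimes F)$ has a Verma flag. Its weight multiplicities are ranks of idempotents, so they do not vary with $\lambda$. It is therefore $M(\lambda+\mu)$. The algebra $p_\mu\mathcal A_\lambda p_\mu$ acts on it faithfully by ad-finite endomorphisms. These come from $U$ by the third fact. ∎

Part (2) allows $\lambda+\mu$ to be singular. This is what lets us reach a wall.

**Corollary 3.1.2.** *There is a constant $c_1$ with the following property. Let $F$ be one of the fixed representations, let $u\in U(\mathfrak g_R)$ have order $d$, and let $a\in\operatorname{End}F_R$. Then*
$$p_\mu(u\otimes a)p_\mu=\Delta(u_\mu)\,p_\mu,$$
*where $u_\mu$ has order $\le d+c_1$ and coefficients in $R[\mathfrak t^*][\prod(\beta^\vee)^{-1}]$.*

*Proof.* Using $x\otimes1=\Delta x-1\otimes x$, write
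$$u\otimes a=\sum_j\Delta(u_j)(1\otimes a_j).$$
Here the $a_j$ are the matrix units and the $u_j\in U(\mathfrak g_R)$ have order $\le d$. Apply Lemma 3.1.1(2) to the finitely many elements $p_\mu(1\otimes a_j)p_\mu$. ∎

### 3.2. Removing one factor

**Proposition 3.2.1.** *Let $(L,\phi)$ be a discrete family, $f_1\in F$ a basic function and $f$ a polynomial on $\tilde K$. Let $u\in U(\mathfrak g_R)$. Then*
$$J_{\phi,s}(f_1f,u)=\sum_\mu J_{\phi+\mu,s}\big(f,\ u_\mu(\lambda+s)\big),$$
*with $u_\mu$ as in Corollary 3.1.2. Each term on the right is continued meromorphically from $s_{\phi+\mu}$ to $s_\phi$ along a convex tube.*

*Proof.* Let $\varepsilon\in F^\vee$ be evaluation at the base point. Then $\varepsilon(hk\cdot f_1)=f_1(k)$ for $h\in H$. Take $s$ generic as in Lemma 1.2.2. Write $X=X_{\phi,s}$ and $\Pi=X\otimes F$. We obtain
$$X(h)X(f_1f)=(1\otimes\varepsilon)\,\Pi(h)\Pi(f)\,(1\otimes f_1)\qquad(h\in H).$$

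Insert $1=\sum p_\mu$, multiply by $X(u)$ and take traces. The integrand of $J_{\phi,s}(f_1f,u)$ becomes $\sum_\mu m_{\mu,s}(h)$, where
$$m_{\mu,s}(h)=\operatorname{tr}\Big(X(h)\,(1\otimes\varepsilon)\Pi(f)\,p_\mu\,(1\otimes f_1)X(u)\Big).$$
This is a $\mathbf C(s)$-linear combination of matrix coefficients of $X_{\phi,s}$.

Put $a=f_1\otimes\varepsilon\in\operatorname{End}F$. By cyclicity of the trace,
$$m_{\mu,s}(h)=\operatorname{tr}\big(\Pi(h)\Pi(f)\,p_\mu(u\otimes a)p_\mu\big).$$
By Corollary 3.1.2, this is the trace of $\Pi(h)\Pi(f)\Pi(u_\mu)$ on the image of $p_\mu$. That trace depends only on composition factors. By Lemma 1.2.2 it is the integrand of $J_{\phi+\mu,s}(f,u_\mu)$.

So $m_{\mu,s}$ is a combination of coefficients of both families. Clear denominators and apply Lemma 1.4.1. ∎

### 3.3. The main theorem

**Theorem 3.3.1.** *Let $(L,\phi)$ be a family of $G$ with $|\lambda|\le B$, and let $(f,u)$ be a test pair of degree $\le B$. Then*
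$$J_{\phi,s}(f,u)\in\Omega(\phi_s)\,A(L).\tag{3.3.1}$$
*If $\phi$ is tempered, then $J_\phi(f,u)\in\Omega(\phi)R$.*

*Proof.* Averaging $f$ on the left over $K_H$ does not change $J$. By Lemma A.1 the average $\bar f$ is a polynomial over $R$ of degree $\le B$. It satisfies
$$\bar f(k_1,k_2)=\bar f(k_2^{-1}k_1,1).$$
Pull everything back to $\tilde G$. By Lemmas 1.1.1 and 1.3.1, it suffices to prove (3.3.1) for families of $\tilde G$, with $f$ a product of at most $2B$ basic functions.

We use induction on the number of factors. Each step increases $|\lambda|$ and the order of $u$ by a bounded amount. Both therefore remain $O(B)$, and a single $N=cB$ serves throughout.

*Reduction to discrete families.* If $\phi$ is not relevant, then $J=0$. Otherwise, by (L1), $J_{\phi,s}(f,u)$ is the restriction to $\mathfrak a_L^*$ of $J_{\phi',s}(f,u)$ for a discrete family $(L',\phi')$. The same is true of $\Omega$. The quotient $J/\Omega$ for $\phi'$ is holomorphic at $s_\phi$. By Lemma 1.3.1, the assertion for $\phi'$ implies the assertion for $\phi$. This reduction changes neither $f$ nor $|\lambda|$.

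*No factors.* Let the family be discrete and $f=1$. Then $J=0$ unless $X_{\phi,s}$ has a $\tilde K$-fixed vector. In that case, by Frobenius reciprocity, a discrete series of $L$ is spherical. This forces the derived group of $L$ to be compact. Hence $X_{\phi,s}$ is the spherical principal series with parameter $s-s_\phi$, and Proposition 2.2.2 applies.

*Inductive step.* Let the family be discrete, and apply Proposition 3.2.1. The coefficients of $u_\mu(\lambda+s)$ lie in $A(L)$, because the $\langle\beta^\vee,\lambda+s\rangle$ are admissible forms. By induction the $\mu$-th term lies in $\Omega((\phi+\mu)_s)A(L)$, and this expression persists along the tube. By Lemma 1.3.2 the term lies in $\Omega(\phi_s)A(L)$. This proves (3.3.1).

If $\phi$ is tempered, then $J/\Omega$ is regular at $s=0$. The last assertion follows from Lemma 1.3.1. ∎

## 4. Periods of arithmetic models

Let $X$ be an irreducible tempered module of $G$ with parameter $\phi$ and real infinitesimal character $\lambda$. Write $\Omega=\Omega(\phi)$, which is a positive real number.

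### 4.1. Rational models

For $\sigma\in\operatorname{Aut}\mathbf C$, let $X^\sigma=X\otimes_{\mathbf C,\sigma}\mathbf C$, with the semilinear map $v\mapsto v^\sigma$.

**Theorem 4.1.1.** *If $\alpha_X\ne0$, then every $X^\sigma$ is tempered, and*
$$\sigma\big(\alpha_X(v,v^\vee)/\Omega\big)=\alpha_{X^\sigma}\big(v^\sigma,(v^\vee)^\sigma\big)/\Omega.$$
*In particular, $\alpha_X/\Omega$ takes values in $k$ on any model of $X$ over a field $k\subset\mathbf C$.*

*Proof.* The test pairs span a $\mathbf Q$-form of the Hecke algebra $\mathcal H$ of $(\mathfrak g,K)$. By Theorem 3.3.1, the linear form $J_\phi/\Omega$ on $\mathcal H$ is defined over $\mathbf Q(i)$.

There are only finitely many irreducible modules with infinitesimal character $\lambda$. By the density theorem, some $b\in\mathcal H$ acts on $X$ as $v\otimes v^\vee$ and kills all the others. Then $J_\phi(b)=\alpha_X(v,v^\vee)$.

Suppose $\sigma$ fixes $i$. Then it fixes the infinitesimal character. So $\sigma(b)$ acts on $X^\sigma$ as $v^\sigma\otimes(v^\vee)^\sigma$ and kills the other irreducible modules with that character. We also have
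$$J_\phi(\sigma b)/\Omega=\sigma\big(J_\phi(b)/\Omega\big).$$
Choosing $v,v^\vee$ with nonzero period shows that $X^\sigma$ lies in the packet of $\phi$. The formula then follows for all $v,v^\vee$.

For complex conjugation the formula is immediate from the integral. These two kinds of automorphisms generate $\operatorname{Aut}\mathbf C$. ∎

**Remark 4.1.2.** Suppose only that the infinitesimal character is algebraic. Evaluate (3.3.1) at an algebraic imaginary $s$ and repeat the argument with $\sigma$ fixing $\overline{\mathbf Q}$. This shows that $\alpha_X/\Omega(\phi)$ takes algebraic values on a model over $\overline{\mathbf Q}$.

### 4.2. Integral models

Here we use one further result. At most one member of a tempered $L$-packet of $G$ has a nonzero continuous $H$-invariant functional. This is [BP, Theorem 12.4.1] for real unitary groups and the main theorem of [Lu] for real orthogonal groups. In the other cases the packets are singletons.

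**Theorem 4.2.1.** *Assume $|\lambda|\le B$. Let $\tau\subset X$ be a $K$-type of multiplicity one with weights of length $\le B$. Let $R'\subset\mathbf C$ be a subring containing $R$. Let $\tau_{R'}$ be a projective $R'$-form of $\tau$ as a representation of $K_{R'}$, and let $\tau^\vee_{R'}\subset X^\vee$ be its dual. Then*
$$\alpha_X(u_1v,u_2v^\vee)\in\Omega\,R'$$
*for all $v\in\tau_{R'}$, $v^\vee\in\tau_{R'}^\vee$ and $u_1,u_2\in U(\mathfrak g_{R'})$ of order $\le B$.*

*Proof.* We may assume $\alpha_X\ne0$. Then only $X$ contributes to $J_\phi$. Put
$$f(k)=\dim\tau\cdot\langle k^{-1}v,v^\vee\rangle.$$
By Schur orthogonality, $X(f)=v\otimes v^\vee$.

The function $f$ lies in $R'[K]$ and has degree $O(B)$ over $\mathbf C$. Apply generic freeness to the graded ring of the degree filtration on $R[K]$. It shows that $f$ is an $R'$-combination of monomials of degree $O(B)$.

With ${}^t$ the principal anti-automorphism,
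$$\alpha_X(u_1v,u_2v^\vee)=\int_H\operatorname{tr}\big(X(h)X(u_1)X(f)X({}^tu_2)\big)\,dh.$$
Moreover,
$$X(u_1)X(f)=\int_Kf(k)\,X(k)\,X(\operatorname{Ad}(k^{-1})u_1)\,dk.$$
So the period is an $R'$-combination of values of $J_\phi$ on test pairs of degree $O(B)$. Enlarge $c$ and apply Theorem 3.3.1. ∎

Together with Lemma 1.3.3, these two theorems give Theorem B.

## Appendix A. Denominators of averaging

**Lemma A.1.** *Let $M$ be an algebraic representation of $K_H$ over $\mathbf Q(i)$ with weights of length $O(B)$. Let $M_R\subset M$ be an $R$-submodule that is stable under $\mathfrak k_{H,R}$ and under fixed rational representatives of the components of $K_H$. Then the projection onto the invariants preserves $M_R$.*

*Proof.* In this proof $\rho$, $\rho^\vee$ and the Weyl group are those of $K_H^0$. For $j\ge1$, let $z_j$ be the central element of $U(\mathfrak k_H)$ with Harish-Chandra image
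$$x\mapsto\prod_w\big(\langle wx-\rho,2\rho^\vee\rangle-j\big).$$
It is a polynomial in $j$ with fixed coefficients, so it preserves $M_R$. It kills each irreducible module whose highest weight $\tau$ satisfies $\langle\tau,2\rho^\vee\rangle=j$. On the trivial module it acts by a product of negative integers of size $j+O(1)$.

Multiply the $z_j$ for $1\le j\le O(B)$. Multiply further by the elements $x-j$, where $0<|j|\le O(B)$ and $x$ runs through a basis of the central cocharacters. The product kills every nontrivial $K_H^0$-constituent of $M$ and acts on the trivial one by a unit of $R$. Divide by this unit and average over the component group. ∎
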